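\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\FF{\mathbb F}
\def\PP{\mathbb P}
\def\GG{\mathbb G}
\def\Aff{\mathbb A}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\fa{\mathfrak a}
\def\ra{\rightarrow}
\def\op{\oplus}
\def\we{\wedge}
\def\ot{\otimes}
\def\om{\omega}
\def\ze{\zeta}
\def\be{\beta}
\def\la{\langle}
\def\rg{\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The rationality of $M_8$ in characteristic two]
{The Pfaffian trivector and the rationality \linebreak
of $M_8$ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_8$ be the moduli space of smooth curves of genus 8. We prove
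that $M_8$ is a rational variety over every field of characteristic
two. In this characteristic the Pfaffian cubic polarizes to an
alternating form, and we use this form to linearize Mukai's
description of $M_8$ by linear sections of the Grassmannian $G(2,6)$.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field is {\it rational} if its function field is
purely transcendental, and {\it stably rational} if $X\times\PP^n$ is
rational for some $n$. For the moduli space $M_g$ of complex curves
the question goes back to Severi, who proved unirationality for
$g\le 10$. By the theorem of Harris and Mumford \cite{HM} and its
later extensions, even this weaker property fails in large genus.
A detailed history of the subject can be found in \cite{Ve}.

\smallskip
Rationality itself has been obtained one genus at a time: by Igusa for
$g=2$ \cite{Ig}, by Shepherd-Barron for $g=4$ and $g=6$
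\cite{SB1,SB3}, and by Katsylo for $g=5$ and $g=3$ \cite{Ka1,Ka2}.
Koll\'ar and Schreyer had shown that $M_g$ is stably rational for all
$g\le 6$ \cite{KS}.

\smallskip
In genus eight the starting point is Mukai's theorem that the general
canonical curve is a linear section of $G(2,6)\subset\PP^{14}$, in an
essentially unique way \cite{Mu}. Thus $M_8$ is birational to the
quotient of the Grassmannian $G(7,\we^2\CC^6)$ by $PGL_6$. The
orthogonal linear space meets the dual Grassmannian in fourteen
self-associated points of $\PP^6$. Such configurations were studied by
Eisenbud and Popescu \cite{EP} and by Petrakiev \cite{Pe}, and
R\'ios Ortiz has recently proved that their moduli space is birational
to $M_8$ \cite{RO1}. He went on to show that $M_g$ is stably rational
over $\CC$ for $g\le 10$, and in particular that $M_8\times\PP^{56}$
is rational \cite{RO2}.

The auxiliary variables are essential to these arguments, since they
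are what allows one to remove the group. As far as we know, $M_8$
itself has not been shown to be rational over any field.

\smallskip
In this paper we settle the rationality problem for $M_8$ in
characteristic two. We show (Theorem \ref{main}) that $M_8$ is
rational over $\FF_2$, hence over all its extensions. The method is
specific to this characteristic, and it leaves the question over
$\CC$ open.

The proof takes place on the Pfaffian side, in the seven dimensional
space $A$ of bivectors orthogonal to the span of the curve. In
characteristic two the full polarization of a cubic form is an
alternating trilinear form. This is the source of the canonical point
of a cubic surface, see \cite{DD}. Moreover a trivector has a divided
square \cite{Re}, which in seven variables is a vector; for the general
trivector it spans the line fixed by $G_2$, compare \cite{CH}. Applied
to the Pfaffian, these facts single out a symplectic form $\om\in A$.
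A second covariant $x$ then splits the six dimensional space into three
planes. In the spirit of the method of covariants \cite{SB2}, we are
reduced to an action of $SL_2^3\rtimes S_3$. The price is a system of
thirteen equations, imposed on a six dimensional symplectic subspace
$A_0\subset x^{\perp}$.

The main step is to solve this system equivariantly. We attach to $A_0$
a canonical pair $(I,J)$ of isotropic three-spaces. The subspaces with
a given pair form an affine space of dimension twelve. On this space
one of the thirteen equations is constant, and the twelve others are
affine linear with a unique solution. So $A_0$ can be traded for
$(I,J)$, and the pairs are easy to parameterize. The open conditions
used on the way are checked by hand on a single example over $\FF_4$.

What remains is the field of invariants of a linear representation of
$SL_2^3\rtimes S_3$, and this is computed directly.

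\section{Preliminaries I : Fields of invariants}

Unless the contrary is stated, varieties are defined over $k=\FF_2$ and
are geometrically integral, and algebraic groups are smooth and affine.
Points are taken in an arbitrary extension $K$ of $k$. We will use two
standard tools, see \cite{CS}. We state them in a form which takes
care of inseparability.

\subsection{Slices}

\begin{lemma}\label{slice}
Let $G$ act on a quasi-projective variety $X$. Let $H$ be a closed
subgroup meeting every component of $G$, and let $S\subset X$ be an
$H$-stable locally closed subvariety. Suppose that for every separably
closed field $K$,

{\rm (i)} each $G(K)$-orbit in $X(K)$ meets $S(K)$;

{\rm (ii)} if $g\in G(K)$ and both $p$ and $gp$ are in $S(K)$, then
$g\in H(K)$.

\noindent Then $k(X)^G\simeq k(S)^H$.
\end{lemma}

\proof The morphism $G\times^HS\ra X$ is bijective on geometric points,
so $k(G\times^HS)$ is purely inseparable over $k(X)$. By (i), applied to
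the generic point, this extension embeds in the separable closure of
$k(X)$. Hence the morphism is birational. \qed

\subsection{Invariant frames}\label{frames}
Let $F$ be an $H$-linearized vector bundle on an $H$-variety $Y$. An
{\it invariant frame} is a basis of the generic fiber of $F$ made of
$H$-invariant rational sections. If $F$ has one, so do its invariant
subbundles and their quotients. Indeed the reduced echelon basis of a
subbundle is unique, so its coefficients in the given frame are
invariant functions.

We write $Z\sim Y\times\Aff^n$ for an equivariant birational
equivalence, the action on $\Aff^n$ being trivial. In this case
$k(Z)^H$ is purely transcendental of degree $n$ over $k(Y)^H$. For
example, if $F$ has rank $n$ and admits an invariant frame, then
$F\sim Y\times\Aff^n$ and $\PP(F)\sim Y\times\Aff^{n-1}$. When $H$ is a
finite group acting faithfully on $Y$, invariant frames always exist
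by Galois descent.

\section{Preliminaries II : Curves of genus 8}

\subsection{Linear sections of $G(2,6)$}
Let $V$ be a vector space of dimension six, let $W=\we^2V$, and let
$\GG=G(2,V^*)\subset\PP(W^*)$. For a general $A\in G(7,W)$ the section
$$C_A=\GG\cap\PP(A^{\perp})$$
is transverse. Since $\GG$ is arithmetically Cohen-Macaulay, of degree
14 and index 6, this is a canonical curve of genus 8, with
$H^0(K_{C_A})=W/A$. The following is proved in \cite{Mu}:

\medskip
{\it Over $\CC$, the map $A\mapsto C_A$ induces a birational map from
the quotient of $G(7,W)$ by $GL(V)$ to $M_8$.}

\medskip
We need the same statement over $\FF_2$, separability included. We
deduce it from the complex case.

\begin{lemma}\label{smooth}
In any characteristic, the Kodaira-Spencer map of the family of
transverse sections $C_A$ is surjective.
\end{lemma}

\proof Let $C=C_A$. The transpose of this map is the coboundary
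$H^0(2K_C)\ra A\ot H^1(\cO_C)$ of the twisted conormal sequence
$$0\ra A\ot\cO_C\ra\Omega_{\GG}(1)_{|C}\ra\cO_C(2K_C)\ra 0.$$
So we have to check that $h^0(\Omega_{\GG}(1)_{|C})\le 7$. By the Koszul
complex of $C$, it is enough to show that $h^1(\Omega_{\GG})=1$ and that
$$H^{j+1}(\Omega_{\GG}(-j))=0\qquad\mbox{for } j=-1 \mbox{ and for }
1\le j\le 6.$$
For $j=6$ this group is dual to $H^1(T_{\GG})$, which is zero in every
characteristic \cite{De}.

For the other values, consider the variety $F$ of flags
$U_1\subset U_2\subset V^*$, with its projections $p$ to $\GG$ and $q$ to
$\PP^5$. Let $L_1=U_1^*$ and $L_2=(U_2/U_1)^*$. The relative cotangent
bundle is $\Omega_q=(V^*/U_2)^*\ot L_2^{-1}$. Hence
$Rp_*\Omega_q=\Omega_{\GG}$ and
$$H^i(\GG,\Omega_{\GG}(-j))=H^i(F,\Omega_q\ot L_1^{-j}L_2^{-j}).$$
On the fibers of $q$ the last bundle is $\Omega_{\PP^4}(-j)$, which is
acyclic for $j=-1,1,2,3$. For $j=0$ the only direct image is
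$R^1q_*\Omega_q=\cO$, whence $h^1(\Omega_{\GG})=1$. For $j=4,5$ only
$R^4q_*$ survives, and it is given by the relative Euler sequence.
For $j=4$ it is $\Omega_{\PP^5}(-2)$, which has no $H^1$. For $j=5$ it is
the kernel of a surjection
$$\Omega_{\PP^5}\ot T_{\PP^5}(-4)\ra\cO_{\PP^5}(-4).$$
By the Euler sequence of $\PP^5$ this kernel has no $H^2$, because
$H^1(\cO(-4))$, $H^2(\Omega(-3))$ and $H^3(\Omega(-4))$ all vanish. \qed

\subsection{Reduction modulo two}
The curves of genus 8 without automorphisms have a fine moduli scheme,
smooth over $\ZZ$, whose fibers are nonempty and geometrically
irreducible \cite{DM,Po}. We will also use geometric reductivity over
$\ZZ$ \cite{Se}, in the form given to it in \cite{FK}:

\medskip
{\it If $R\ra R'$ is an equivariant surjection of commutative rings
acted on by the group scheme $SL_{n,\ZZ}$, then every invariant of $R'$
has a positive power which is the image of an invariant of $R$.}

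\begin{proposition}\label{mukai}
For $k=\FF_2$ we have $k(M_8)=k(G(7,W))^{GL(V)}$.
\end{proposition}

\proof By Lemma \ref{smooth}, the field $k(G(7,W))$ is a separable
extension of $k(M_8)$, and the latter consists of invariant functions.

Conversely let $f\ne 0,1$ be an invariant function. The homogeneous
coordinate ring of the Grassmannian is factorial and $SL_6$ has no
nontrivial characters. So $f=a/b$, where $a$ and $b$ are invariants of
$SL_6$ of the same degree. For some $m>0$, both $a^m$ and $b^m$ lift to
homogeneous invariants over $\ZZ$. By Mukai's theorem their ratio
belongs to $\QQ(M_8)$. It also belongs to the local ring of
$G(7,W)_{\ZZ}$ at the generic point of the fiber over $2$. This discrete
valuation ring dominates the corresponding one for the moduli scheme,
which is therefore its intersection with $\QQ(M_8)$. Reducing modulo
two we get $f^m\in k(M_8)$. In the same way a power of $f+1$ lies in
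$k(M_8)$.

In particular $f$ is separable algebraic over $k(M_8)$. Suppose that it
has a conjugate $f'\ne f$. Then $f'=uf$ and $f'+1=u'(f+1)$ for some
roots of unity $u,u'$ with $u\ne 1$. Thus $(u+u')f=1+u'$, which forces
$u\ne u'$. So $f$ is algebraic over $k$, hence belongs to $k$, a
contradiction. \qed

\section{The Pfaffian trivector}

\subsection{A canonical symplectic form}
We fix a generator of $\we^6V$. The full polarization of the cubic form
$\Pf$ on $W$ is
$$t(a,b,c)=a\we b\we c.$$
In characteristic two $a\we a=0$ for every bivector $a$, so $t$ is
alternating. Its divided square is
$$s(a_1,\ldots,a_6)=\sum t(a_i,a_j,a_l)\,t(a_m,a_n,a_p),$$
where the sum is over the ten unordered partitions of $\{1,\ldots,6\}$
into two triples. This form is alternating as well. Indeed it is
symmetric, and when $a_1=a_2$ the partitions which keep $1$ and $2$
together contribute zero, while the six others cancel in pairs.

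If $A\in G(7,W)$ and $s_{|A}\ne 0$, the kernel of $s_{|A}$ is a line in
$A$. We call it the {\it vertex} of $A$. It is equivariant under $GL(V)$.

\subsection{Subspaces with a given vertex}
Let $\om\in W$ be nondegenerate, and let $W_0$ be the kernel of the
differential of $\Pf$ at $\om$. By Euler's formula $W=K\om\op W_0$. The
form
$$\be(a,b)=t(\om,a,b)$$
is symplectic on $W_0$, as the formulas of \ref{coord} show. From now on
the symbol $\perp$ refers to $\be$. We define an alternating bracket
on $W_0$ by
$$\be([a,b],c)=t(a,b,c)\qquad\mbox{for all } c\in W_0.$$
If $A_0\subset W_0$ is a symplectic subspace of dimension six, with
symplectic basis $e_i,f_i$, we let
$$\xi(A_0)=[e_1,f_1]+[e_2,f_2]+[e_3,f_3].$$
This vector does not depend on the basis, because $\sum e_i\we f_i$ does
not.

\begin{lemma}\label{vertex}
Let $A=K\om\op A_0$. Then $\om$ lies in the kernel of $s_{|A}$ if and only
if $\xi(A_0)$ is orthogonal to $A_0$.
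\end{lemma}

\proof We must evaluate $s$ on $\om$ and five of the six basis vectors.
If $f_3$ is the omitted one, we get
$$s(\om,e_1,f_1,e_2,f_2,e_3)=t(e_2,f_2,e_3)+t(e_1,f_1,e_3)
=\be(\xi(A_0),e_3).$$
The five other cases are symmetric. \qed

\medskip
Call $x\in W_0$ {\it regular} if the cubic polynomial $\Pf(x+T\om)$ has
three distinct roots $x_0,x_1,x_2$. Over a separably closed field, the
tensors $x+x_i\om$ then have rank exactly four. Their kernels in $V^*$
are the eigenspaces of $\om^{-1}x$, and they are mutually orthogonal for
$\om$. Dually, we get a decomposition into planes
\begin{equation}\label{normal}
V=V_0\op V_1\op V_2,\qquad \om=\sum\om_i,\qquad x=\sum x_i\om_i,
\end{equation}
where $\om_i$ generates $\we^2V_i$ and $x_0+x_1+x_2=0$. It is unique up
to the order of the factors.

\subsection{Coordinates}\label{coord}
We now fix such a decomposition over $k$, with bases $v_i,v_i'$ of $V_i$
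and $\om_i=v_i\we v_i'$. The indices are read modulo three. The group
$$H=SL_2^3\rtimes S_3\subset GL(V)$$
preserves $\om$, $t$, $\be$ and the bracket. We have $W_0=\fa\op E$, where
$$\fa=\Big\{\sum x_i\om_i\ :\ \sum x_i=0\Big\},\qquad
E=E_0\op E_1\op E_2,\qquad E_i=V_{i+1}\ot V_{i+2}.$$

Let $M$ be the algebra of $2\times 2$ matrices, and let $\bar a$ be the
adjugate of $a\in M$. We identify $E_i$ with $M$ by writing the block of
index $(i+1,i+2)$ of an alternating matrix as $a_i\epsilon$, where
$\epsilon=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then
$SL_2^3$ acts by $a_i\mapsto g_{i+1}a_ig_{i+2}^{-1}$, and
$$\Pf\Big(\sum x_i\om_i+a\Big)=x_0x_1x_2+\sum x_i\det(a_i)+\tr(a_0a_1a_2).$$
Polarizing, we find that $\fa$ and $E$ are orthogonal, with
$$\be(x,x')=\sum x_ix_i',\qquad \be(a,b)=\sum\tr(a_i\bar b_i)$$
for $x,x'\in\fa$ and $a,b\in E$. Moreover $[\fa,\fa]=0$, and $[x,a]$ is the
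element of $E$ with components $x_ia_i$. Finally, $[a,b]$ is determined by
\begin{equation}\label{bracket}
[a,b]_i=\overline{a_{i+1}b_{i+2}+b_{i+1}a_{i+2}},\qquad
\be([a,b],x)=\sum x_i\tr(a_i\bar b_i).
\end{equation}

Given a regular $x\in\fa$, we denote by $D$ the operator $[x,\cdot\,]$ on
$E$. It is self-adjoint, the form $\be(Da,b)=t(x,a,b)$ is alternating,
and the eigenvalues $x_i=x_{i+1}+x_{i+2}$ are distinct and nonzero. Note that
\begin{equation}\label{intrinsic}
E=[x,W_0],\qquad x^{\perp}=Kx\op E.
\end{equation}

\section{Pairs of isotropic three-spaces}

In view of Lemma \ref{vertex}, we have to describe the symplectic
six-spaces $A_0$ such that
\begin{equation}\label{system}
A_0\subset x^{\perp},\qquad \xi(A_0)\in Kx,
\end{equation}
for a regular $x\in\fa$. The subspaces constructed below only depend on
the class $[x]\in\PP(\fa)$.

\subsection{Linearizing the equations}\label{linear}
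We say that two three dimensional subspaces $I,J$ of $E$ form an
{\it adapted pair} if $I\op J$ is Lagrangian in $E$ and $\be(DI,J)=0$.
Then $J^+=J\op Kx$ is isotropic in $W_0$, and $(J^+)^{\perp}$ has dimension
ten. We denote by $\Aff(I,J)$ the set of complements to $J^+$ in
$(J^+)^{\perp}$ which contain $I$. They are symplectic six-spaces
contained in $x^{\perp}$.

Choose one of them, say $A_0$, with a symplectic basis $e_i,f_i$ such that
the $e_i$ span $I$. Any member of $\Aff(I,J)$ has a unique basis of the
form $e_i,\,f_i+g_i$ with $g_i\in J^+$, and this basis is again symplectic.
So $\Aff(I,J)$ is an affine space under $I\ot J^+$, and $\xi$ restricts to
it as the affine map
$$(g_1,g_2,g_3)\mapsto \xi(A_0)+\sum\,[e_i,g_i].$$
Since the pair is adapted, $t(x,I,J^+)=0$, that is $[I,J^+]\subset x^{\perp}$.
Therefore the function $\be(x,\xi(A_0))$ is constant on $\Aff(I,J)$. We call
the pair {\it balanced} if this constant is zero. The bracket also induces
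a linear map
$$\Phi:I\ot J^+\longrightarrow x^{\perp}/Kx\simeq E$$
between two spaces of dimension twelve. We have obtained:

\begin{proposition}\label{unique}
If $(I,J)$ is balanced and $\Phi$ is bijective, then $\Aff(I,J)$ contains
exactly one solution of \eqref{system}. It is given by Cramer's rule.
\end{proposition}

\subsection{The pair attached to a subspace}\label{attached}
Let $A_0\subset x^{\perp}$ be any symplectic six-space. Since $x$ spans the
radical of $x^{\perp}$, the space $A_0$ projects isometrically onto a
subspace $A'$ of $E$, and
$$A_0=\{a+\be(y,a)x\ :\ a\in A'\}$$
for a unique $y\in A'$. Let $A''$ be the orthogonal of $A'$ in $E$. Let
$B:A'\ra A''$ be the composition of $D$ with the projection to $A''$, and
let $N=B^*B\in End(A')$, where $B^*$ is the adjoint of $B$. We say that
$A_0$ is {\it cyclic} if $B$ is invertible and $y,Ny,N^2y$ are independent.

\begin{lemma}\label{cyclic}
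A cyclic $A_0$ belongs to $\Aff(I,J)$ for exactly one adapted pair, namely
$$I=\la y,Ny,N^2y\rg,\qquad J=BI.$$
\end{lemma}

\proof According to the parity of $i+j$, the product $\be(N^iy,N^jy)$ is of
the form $\be(N^ly,N^ly)$ or $\be(BN^ly,BN^ly)$, so it vanishes. The span of
all the $N^iy$ is thus isotropic in $A'$. It must coincide with $I$, which is
therefore Lagrangian in $A'$ and stable under $N$. Hence
$$\be(DI,J)=\be(BI,BI)=\be(NI,I)=0,$$
and the pair is adapted. Since $\be(y,I)=0$ we have $I\subset A_0$. Since
$A_0$ is symplectic and orthogonal to $J^+$, it belongs to $\Aff(I,J)$.

Conversely, suppose that $A_0\in\Aff(I,J)$ for some adapted pair. From
$I\subset A_0\cap E$ we see that $I$ is a Lagrangian subspace of $A'$
orthogonal to $y$, so $y\in I$. Next, $J$ is Lagrangian in $A''$ and
orthogonal to $BI$, so $J=BI$. Then $\be(NI,I)=0$, which means that
$NI\subset I$. This determines $I$ and $J$. \qed

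\subsection{Balanced pairs}\label{balanced}
In this subsection orthogonals are taken in $E$. Let $I\subset E$ be an
isotropic three-space such that
\begin{equation}\label{general}
\be(DI,I)\ne 0,\qquad I\cap DI=0.
\end{equation}
The alternating form $\be(D\cdot,\cdot)$ has a one dimensional kernel $Kr$
on $I$. We let $C=(I+DI)^{\perp}$, a space of dimension six.

\begin{lemma}\label{line}
The radical $R$ of $C$ is a plane containing $r$. There is a unique line
$\ell\subset R$, distinct from $Kr$, such that the balanced pairs $(I,J)$ are
given by the isotropic three-spaces $J$ with
$$\ell\subset J\subset C,\qquad r\notin J.$$
\end{lemma}

\proof Complete $r$ to a basis of $I$ by vectors $e_1,e_2$ with
$\be(De_1,e_2)=1$. Let $c=\be(De_1,De_2)$, and
$$f_1=De_2+ce_2,\qquad f_2=De_1.$$
Then $e_1,f_1,e_2,f_2$ is a symplectic basis of a subspace $P$, orthogonal to
$r$. The projection of $Dr$ to $P^{\perp}$ is
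$$\tilde r=Dr+\be(Dr,f_1)e_1+\be(Dr,f_2)e_2.$$
Thus $I+DI=P\op\la r,\tilde r\rg$ with $\be(r,\tilde r)=0$. So
$R=\la r,\tilde r\rg$ is the common radical of $I+DI$ and $C$.

Since $C\cap I=Kr$, the pair $(I,J)$ is adapted exactly when $J\subset C$ is
isotropic and does not contain $r$. The image of such a $J$ in the symplectic
four-space $C/R$ has dimension at most two. So $J\cap R$ is a line, spanned
by $\tilde r+\rho r$ for some scalar $\rho$, and every value of $\rho$ occurs.

Choose $f\in P^{\perp}\cap J^{\perp}$ with $\be(r,f)=1$. Then
$A_0=P\op\la r,f\rg$ belongs to $\Aff(I,J)$, and
$$\be(x,\xi(A_0))=\be(De_1,f_1)+\be(De_2,f_2)+\be(\tilde r,f)=0+c+\rho.$$
Hence the pair is balanced if and only if $J$ contains the line $\ell$
spanned by $\tilde r+cr$. \qed

\medskip\noindent {\bf Definition}.
{\it Let $\cP$ be the variety of triples $([x],I,J)$, where $x\in\fa$ is
regular, $I$ satisfies \eqref{general}, and $(I,J)$ is balanced.}

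\medskip
The Grassmannian $IG(3,E)$ of isotropic three-spaces is irreducible of
dimension $24$. By Lemma \ref{line}, to give $J$ is to give a Lagrangian
plane in $C/R$, and then a complement to $Kr$ in its preimage in $C/\ell$.
So $\cP$ is an $\Aff^2$-bundle over a bundle of three dimensional
quadrics over an open subset of $\PP(\fa)\times IG(3,E)$. In particular it is
geometrically irreducible, of dimension $2+3+25=30$.

\section{A slice for the linear sections}

\subsection{Good subspaces}
We say that $A\in G(7,W)$ is {\it good} if the following conditions hold.

\smallskip
{\it
\begin{enumerate}
\item[(a)] The form $s_{|A}$ is nonzero, and the vertex of $A$ is spanned by
a nondegenerate tensor $\om$.
\item[(b)] The space $A_0=A\cap W_0$ is symplectic, and $x=\xi(A_0)$ is regular.
\item[(c)] The space $A_0$ is cyclic.
\item[(d)] Its adapted pair satisfies \eqref{general}, and $\Phi$ is bijective.
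\end{enumerate}
}

\smallskip\noindent
Here $W_0$, $\be$ and $\xi$ are taken with respect to the vertex of $A$. By
Lemma \ref{vertex} we have $A_0\subset x^{\perp}$, and by \eqref{intrinsic}
the space $E$ and the operator $D$ are determined by $\om$ and $x$. So (c) and
(d) make sense for any $A$ satisfying (a) and (b). None of the conditions
depends on the scaling of $\om$ or $x$, and they define a $GL(V)$-stable open
subset of $G(7,W)$.

\begin{proposition}\label{exist}
Good subspaces exist.
\end{proposition}

\proof We use the coordinates of \ref{coord}, over the field
$\FF_4=\{0,1,\ze,\ze^2\}$. We let
$$x=\om_0+\ze\om_1+\ze^2\om_2.$$
For $a\in M$ and $m\in\ZZ/3$, denote by $a^{(m)}$ the element of $E$ with
components $\ze^{mi}a$. The cyclic permutation of the planes $V_i$ defines a
$\ZZ/3$-grading of $W_0$, in which $a^{(m)}$ has weight $m$ and $x$ has weight
one. The forms $\be$ and $t$ have weight zero. We have $Da^{(m)}=a^{(m+1)}$ and
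$\be(a^{(m)},b^{(-m)})=\tr(a\bar b)$.

If $u$ and $v$ have weights $m$ and $n$, we write the component of $[u,v]$ in
$E$ as $\overline{\{u,v\}}^{\,(m+n)}$, with $\{u,v\}\in M$. By \eqref{bracket},
$$\{a^{(m)},b^{(n)}\}=\ze^{m-n}ab+\ze^{n-m}ba,\qquad \{a^{(m)},x\}=\bar a.$$
The component of $[a^{(m)},b^{(n)}]$ in $\fa$ is zero if $m+n=0$, and it is
$\tr(a\bar b)x$ if $m+n=1$.

We abbreviate the matrix
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ to $(a,b,c,d)$. Its
adjugate is $(d,b,c,a)$, and the pairing is $ad'+da'+bc'+cb'$. Let
$$\begin{array}{lll}
e_0=(0,0,1,1)^{(0)},\quad & f_0=(0,1,\ze^2,0)^{(0)},\quad & g_0=(\ze,\ze,1,0)^{(0)},\\
e_1=(1,1,0,0)^{(1)}, & f_1=(0,\ze,1,1)^{(1)}, & g_1=(0,1,0,0)^{(1)},\\
e_2=(1,0,0,0)^{(2)}, & f_2=(1,1,0,1)^{(2)}, & g_2=(1,1,0,0)^{(2)}.
\end{array}$$
The spaces $I=\la e_0,e_1,e_2\rg$ and $J=\la g_0,g_1,g_2\rg$ form an adapted
pair. The couples
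$$(e_0,f_0),\qquad (e_1,f_2),\qquad (e_2,f_1+x)$$
form a symplectic basis of a subspace $A_0\in\Aff(I,J)$, for which $y=e_2$.

\smallskip
{\it First step: $A_0$ is cyclic}. The three planes of $M$ spanned by the
matrices of $e_m$ and $f_m$, for $m=0,1,2$, are pairwise transverse. So
$DA'\cap A'=0$, and $B$ is invertible. Then $N$ is invertible and raises
weights by two. The vectors $y,Ny,N^2y$ are thus nonzero and of distinct
weights.

\smallskip
{\it Second step: condition} (d). We have $\be(De_0,e_2)=1$, and the matrices
of $e_0,e_1,e_2$ are pairwise independent. This gives \eqref{general}. The map
$\Phi$ splits into three blocks according to the weight $w$, as follows:
$$\begin{array}{c|cccc}
w & \{e_{w-1},x\} & \{e_0,g_w\} & \{e_1,g_{w-1}\} & \{e_2,g_{w-2}\}\\ \hline
0 & (0,0,0,1) & (\ze,\ze,\ze^2,\ze) & (1,1,0,0) & (0,\ze,0,0)\\
1 & (1,0,1,0) & (\ze,\ze,0,\ze^2) & (0,\ze,\ze^2,\ze^2) & (0,1,0,0)\\
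2 & (0,1,0,1) & (\ze^2,\ze^2,\ze,\ze) & (0,1,0,0) & (\ze,1,\ze,0)
\end{array}$$
The three determinants are $1$, $\ze^2$ and $\ze$. So $\Phi$ is bijective.

\smallskip
{\it Third step: $s$ does not vanish on $A_0$}. If $u$ and $v$ have weights one
and two, then $t(a^{(0)},u,v)=\tr(a\{u,v\})$. We find
$$\begin{array}{cc|ccc}
u & v & \{u,v\} & t(e_0,u,v) & t(f_0,u,v)\\ \hline
e_1 & e_2 & (1,\ze,0,0) & \ze & 1\\
e_1 & f_2 & (1,\ze,0,0) & \ze & 1\\
f_1+x & e_2 & (0,\ze^2,\ze^2,1) & \ze & 1\\
f_1+x & f_2 & (\ze^2,1,1,\ze^2) & \ze & \ze
\end{array}$$
For reasons of weight, $t$ vanishes on all the other triples of basis vectors.
So the value of $s$ on the basis of $A_0$ is $\ze(1+1+1+\ze)=1$.

\smallskip
{\it Last step: a deformation}. We have $\{e_0,f_0\}=(1,1,\ze^2,1)$. Adding the
two middle rows of the last table, we get $\xi(A_0)=0$. On the other hand, the
matrix of $e_2+f_2$ is the adjugate of that of $g_2$. These two matrices commute
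and their pairing is one, so that
$$[e_2+f_2,g_2]=x.$$
Let $A_0(\lambda)$ be obtained by adding $\lambda g_2$ to each of the two basis
vectors $e_1$ and $f_1+x$. The new basis is still symplectic and contained in
$x^{\perp}$, and
$$\xi(A_0(\lambda))=\lambda x.$$
For fixed $x$ the properties established in the first three steps are open, so
they hold for $A_0(\lambda)$ when $\lambda$ is general. By Lemma \ref{vertex},
the space $K\om\op A_0(\lambda)$ then has vertex $K\om$, and it is good. \qed

\subsection{The slice}
Let $\Sigma$ be the set of good subspaces whose vertex is our fixed line $K\om$,
and for which $\xi(A_0)\in\fa$. It is locally closed in $G(7,W)$, and we give it
its reduced structure. It is nonempty by the preceding proof.

\begin{proposition}\label{open}
The set $\Sigma$ is $H$-equivariantly isomorphic to a dense open subset of $\cP$.
\end{proposition}

\proof To $A\in\Sigma$ we attach the class of $x=\xi(A_0)$ and the pair $(I,J)$
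of Lemma \ref{cyclic}. This pair is balanced because $\be(x,x)=0$. We get an
equivariant morphism from $\Sigma$ to the open subset $\cP'$ of $\cP$ where
$\Phi$ is bijective.

In the other direction, Proposition \ref{unique} gives a morphism from $\cP'$ to
$G(7,W)$. It sends a triple to $A=K\om\op A_0$, where $A_0\in\Aff(I,J)$ is the
solution of \eqref{system}. Let $\cP''$ be the open subset where $A$ is good.
On $\cP''$ the vertex of $A$ is $K\om$ by Lemma \ref{vertex}, and $\xi(A_0)$ is a
nonzero multiple of $x$. So $\cP''$ is mapped to $\Sigma$. By the uniqueness
statements in \ref{unique} and \ref{cyclic}, we have two mutually inverse
morphisms between $\Sigma$ and $\cP''$. \qed

\begin{corollary}\label{reduction}
We have $k(M_8)\simeq k(\cP)^H$.
\end{corollary}

\proof Let $H^+\subset GL(V)$ be the semidirect product by $S_3$ of the group
of triples $(g_0,g_1,g_2)\in GL_2^3$ with equal determinants. It is the
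stabilizer of the line $K\om$ and of the unordered triple of planes $V_i$. We
apply Lemma \ref{slice} to the action of $GL(V)$ on the set of good subspaces,
with the subgroup $H^+$ and the subvariety $\Sigma$. The two hypotheses follow
from the existence and the uniqueness of the normal form \eqref{normal}. Over an
algebraically closed field $H^+$ is generated by $H$ and the scalars, and the
latter act trivially on $G(7,W)$. Hence
$$k(G(7,W))^{GL(V)}\simeq k(\Sigma)^{H^+}=k(\Sigma)^H,$$
and we conclude by Propositions \ref{mukai} and \ref{open}. \qed

\section{The main result}

We first compare $\cP$ with the linear representation $\fa\op E\op E$ of $H$.

\begin{proposition}\label{linearize}
We have $\cP\sim(\fa\op E\op E)\times\Aff^4$.
\end{proposition}

\proof Orthogonals are again taken in $E$. Let $Y$ be the variety of triples
$([x],[r],[e])$, where $x\in\fa$ is regular, $r\in E$ has three nonzero components,
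and
$$[e]\in\PP\big(\la r,Dr,D^2r\rg^{\perp}/Kr\big).$$
Its dimension is $1+11+7=19$. Note that $\la r,Dr,D^2r\rg$ is the span of the
components $r_i$ of $r$. In particular $[r,e]\in E$ by \eqref{bracket}.

We claim that the bundle $E\times Y$ has an invariant frame. Consider the
invariants $n(r)=\sum\det(r_i)$ and $\tau(r)=\tr(r_0r_1r_2)$, and the gradient
$r^{\#}$ of $\tau$, whose components are $\overline{r_{i+1}r_{i+2}}$. We have
$\be(r_i,r_i^{\#})=\tau(r)$ for each $i$. Let $\sigma_2,\sigma_3$ denote the
elementary symmetric functions of the $x_i$. A general point of $Y$ has unique
representatives $x,r,e$ such that
$$\sigma_2(x)=\sigma_3(x),\quad n(r)=\tau(r),\quad \be(r^{\#},e)=0,\quad
\be(Dr^{\#},e)=1.$$
This gives twelve invariant rational sections
$$D^jr,\quad D^jr^{\#},\quad D^je,\quad D^j[r,e]\qquad (0\le j\le 2).$$
They form a basis of $E$ as soon as the components of $r,r^{\#},e,[r,e]$ form a
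basis of each $E_i$. This is an open condition, which does not depend on the
representatives. It holds for $r=(1,0,0,0)^{(0)}$ and $e=(0,1,1,0)^{(1)}$, since
then $r^{\#}=(0,0,0,1)^{(0)}$ and $[r,e]=(0,\ze^2,\ze,0)^{(1)}$. The claim is proved.

When $\tau(r)\ne 0$, the space $\la r^{\#},Dr^{\#},D^2r^{\#}\rg$ is a complement to
$\la r,Dr,D^2r\rg^{\perp}$. So a general point of $\fa\op E\op E$ can be written
uniquely as
$$\big(\lambda_1x,\ \lambda_2r,\
\lambda_3e+\lambda_4r+\lambda_5r^{\#}+\lambda_6Dr^{\#}+\lambda_7D^2r^{\#}\big),$$
with $x,r,e$ normalized as above, and all these data depend rationally on the
point. Therefore
\begin{equation}\label{seven}
\fa\op E\op E\sim Y\times\Aff^7.
\end{equation}

Now let $Y'\ra Y$ be the $\PP^6$-bundle of classes
$[e']\in\PP\big(\la r,Dr,e\rg^{\perp}/\la r,e\rg\big)$. By \ref{frames} we have
$Y'\sim Y\times\Aff^6$. The space $I=\la r,e,e'\rg$ is isotropic, and we get an
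equivariant morphism
$$Y'\longrightarrow\PP(\fa)\times IG(3,E)$$
between varieties of dimension $25$. At a general point of $Y$, neither $De$ nor
$D^2r$ belongs to $\la r,Dr,e\rg$. So $\be(De,e')$ and $\be(D^2r,e')$ are nonzero
for general $e'$. Then $Kr$ is recovered as the kernel of $\be(D\cdot,\cdot)$ on
$I$, and $\la r,e\rg$ as the kernel of $\be(D^2r,\cdot)$ on $I$. Our morphism has
a rational left inverse, hence it is birational.

Over an open subset of $Y'$, the spaces $\ell$, $Kr$ and $C$ of Lemma \ref{line}
are invariant subbundles of $E$, and $\be$ is invariant. By \ref{frames}, $C$ has
an invariant frame $z,r,u_1,u_1',u_2,u_2'$, where $z$ spans $\ell$ and the last
four vectors form a symplectic basis of their span. The general $J$ is then
$$\la z,\ u_1+\mu_1u_1'+\mu_2u_2'+\mu_4r,\ u_2+\mu_2u_1'+\mu_3u_2'+\mu_5r\rg,$$
with five free invariant parameters. So
$\cP\sim Y'\times\Aff^5\sim Y\times\Aff^{11}$. Comparing with \eqref{seven} we get
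the result. \qed

\begin{lemma}\label{last}
The field $k(\fa\op E\op E)^H$ is purely transcendental over $k$, of degree $17$.
\end{lemma}

\proof Let $E'\subset E$ be the space of triples of diagonal matrices. It is
spanned by the $v_i\we v_j'$ for $i\ne j$. Let $T\subset SL_2^3$ be the diagonal
torus, let $\iota\in SL_2^3$ exchange $v_i$ and $v_i'$ for all $i$, and let
$\Gamma=S_3\times\la\iota\rg$.

Suppose that $r\in E$ has invertible components and that $\tau(r)\ne 0$. Then
$r_0r_1r_2$ has a separable characteristic polynomial. Over a separably closed
field, its two eigenlines and their transforms by the $r_i$ split each $V_i$
into two lines, and this is the only splitting compatible with $r$. So $r$ can
be moved into $E'$, by an element of $H$ which is unique up to $T\rtimes\Gamma$.
By Lemma \ref{slice},
$$k(\fa\op E\op E)^H\simeq k(\fa\op E'\op E)^{T\rtimes\Gamma}.$$

Denote by $p_{ij}$ and $q_{ij}$ the coefficients of $v_i\we v_j'$ on the summands
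$E'$ and $E$ respectively. On the summand $E$, denote by $b_i$ and $c_i$ those of
$v_{i+1}\we v_{i+2}$ and $v'_{i+1}\we v'_{i+2}$. The functions
$$x_i,\qquad m_i=b_ic_i,\qquad P_{ij}=p_{ij}b_ic_j,\qquad Q_{ij}=q_{ij}b_ic_j$$
are invariant under $T$. Together with $b_0,b_1,b_2$, whose weights are independent,
they generate the function field. So they generate the field of $T$-invariants,
and their only relation is $\sum x_i=0$.

The group $\Gamma$ acts linearly on the space of dimension $17$ spanned by these
functions. Indeed $S_3$ permutes the indices, while $\iota$ fixes $x_i$ and $m_i$
and transposes $(P_{ij})$ and $(Q_{ij})$. Let
$$w=P_{01}+P_{12}+P_{20},\qquad w'=P_{10}+P_{21}+P_{02}.$$
Both $\iota$ and the odd permutations exchange $w$ and $w'$. So the span of the
$x_i$, $w$ and $w'$ is a faithful subrepresentation of dimension four. On it
$\Gamma$ acts as the product of the permutation groups of $\{x_0,x_1,x_2\}$ and
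$\{w,w'\}$, with field of invariants
$$k\big(\sigma_2(x),\ \sigma_3(x),\ w+w',\ ww'\big).$$
By Galois descent, the thirteen remaining variables can be replaced by invariant
ones, through an affine linear substitution over $k(x_0,x_1,w,w')$. \qed

\begin{theorem}\label{main}
The moduli space $M_8$ is rational over every field of characteristic two.
\end{theorem}

\proof It is enough to treat the case of $k=\FF_2$. By Corollary \ref{reduction}
the function field of $M_8$ is $k(\cP)^H$. By Proposition \ref{linearize} this is a
purely transcendental extension of degree four of $k(\fa\op E\op E)^H$. By Lemma
\ref{last} it is therefore purely transcendental over $k$, of degree $21$. \qed

\begin{thebibliography}{RO2}

\bibitem[CH]{CH} A.~M.~Cohen, A.~G.~Helminck, {\it Trilinear alternating forms on a
vector space of dimension 7}, Comm. Algebra {\bf 16} (1988), 1--25.

\bibitem[CS]{CS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, {\it The rationality problem
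for fields of invariants under linear algebraic groups}, in Algebraic groups and
homogeneous spaces, Narosa, 2007, 113--186.

\bibitem[DM]{DM} P.~Deligne, D.~Mumford, {\it The irreducibility of the space of curves
of given genus}, Publ. Math. IHES {\bf 36} (1969), 75--109.

\bibitem[De]{De} M.~Demazure, {\it Automorphismes et d\'eformations des vari\'et\'es de
Borel}, Invent. Math. {\bf 39} (1977), 179--186.

\bibitem[DD]{DD} I.~Dolgachev, A.~Duncan, {\it Automorphisms of cubic surfaces in
positive characteristic}, Izv. Math. {\bf 83} (2019), no.~3.

\bibitem[EP]{EP} D.~Eisenbud, S.~Popescu, {\it The projective geometry of the Gale
transform}, J. Algebra {\bf 230} (2000), 127--173.

\bibitem[FK]{FK} V.~Franjou, W.~van der Kallen, {\it Power reductivity over an arbitrary
base}, Doc. Math., Extra Volume Suslin (2010), 171--195.

\bibitem[HM]{HM} J.~Harris, D.~Mumford, {\it On the Kodaira dimension of the moduli
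space of curves}, Invent. Math. {\bf 67} (1982), 23--88.

\bibitem[Ig]{Ig} J.~Igusa, {\it Arithmetic variety of moduli for genus two}, Ann. of
Math. {\bf 72} (1960), 612--649.

\bibitem[Ka1]{Ka1} P.~Katsylo, {\it Rationality of the moduli variety of curves of genus
5}, Mat. Sb. {\bf 182} (1991), 457--464.

\bibitem[Ka2]{Ka2} P.~Katsylo, {\it Rationality of the moduli variety of curves of genus
3}, Comment. Math. Helv. {\bf 71} (1996), 507--524.

\bibitem[KS]{KS} J.~Koll\'ar, F.-O.~Schreyer, {\it The moduli of curves is stably
rational for $g\le 6$}, Duke Math. J. {\bf 51} (1984), 239--242.

\bibitem[Mu]{Mu} S.~Mukai, {\it Curves and Grassmannians}, in Algebraic geometry and
related topics (Inchon, 1992), International Press, 1993, 19--40.

\bibitem[Pe]{Pe} I.~Petrakiev, {\it On self-associated sets of points in small
projective spaces}, arXiv:math/0604518.

\bibitem[Po]{Po} B.~Poonen, {\it Varieties without extra automorphisms I: curves}, Math.
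Res. Lett. {\bf 7} (2000), 67--76.

\bibitem[Re]{Re} Ph.~Revoy, {\it Formes altern\'ees et puissances divis\'ees},
S\'eminaire Dubreil, Alg\`ebre {\bf 26} (1972--73).

\bibitem[RO1]{RO1} \'A.~D.~R\'ios Ortiz, {\it Canonical curves from self-associated
points}, arXiv:2612.13979.

\bibitem[RO2]{RO2} \'A.~D.~R\'ios Ortiz, {\it The moduli of curves is stably rational
for $g\le 10$}, arXiv:2612.18104.

\bibitem[Se]{Se} C.~S.~Seshadri, {\it Geometric reductivity over arbitrary base}, Adv.
Math. {\bf 26} (1977), 225--274.

\bibitem[SB1]{SB1} N.~I.~Shepherd-Barron, {\it The rationality of certain spaces
associated to trigonal curves}, Proc. Sympos. Pure Math. {\bf 46}, Part 1 (1987),
165--171.

\bibitem[SB2]{SB2} N.~I.~Shepherd-Barron, {\it The rationality of some moduli spaces of
plane curves}, Compositio Math. {\bf 67} (1988), 51--88.

\bibitem[SB3]{SB3} N.~I.~Shepherd-Barron, {\it Invariant theory for $S_5$ and the
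rationality of $M_6$}, Compositio Math. {\bf 70} (1989), 13--25.

\bibitem[Ve]{Ve} A.~Verra, {\it Rational parametrizations of moduli spaces of curves},
arXiv:1112.6095.

\end{thebibliography}

\end{document}
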